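\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\sph}{\nu_{\mathrm{sph}}}

\begin{document}
\title[The Local Limit Conjecture on Semisimple Lie Groups]{Counterexamples to the Local Limit Conjecture on Semisimple Lie Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Bougerol's local limit theorem has been conjectured to hold for every non-degenerate probability measure with finite second moment on a non-compact semisimple Lie group. We show that this is false for every such group. The counterexamples are symmetric, finitely supported and have algebraic entries. In the positive direction, for symmetric measures we lift Kogler's local limit theorem from the symmetric space to the group. On a simple Lie group, both behaviours occur among measures with the same finite support.
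\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $G$ be a non-compact connected semisimple Lie group with finite center, $X=G/K$ its symmetric space and $\Omega=G/P$ its Furstenberg boundary. Let $\mu$ be a symmetric probability measure on $G$. It is called non-degenerate if its support generates a dense semigroup. Put $\sigma=\|\lambda_G(\mu)\|$, where $\lambda_G$ is the left regular representation. Put $\ell=2p+d$, where $p$ counts the positive indivisible roots and $d$ is the real rank. The local limit theorem on $G$ asserts that, for some continuous function $\psi_0\neq0$,
\begin{equation}\label{LLTG}
\lim_{n\to\infty}\frac{n^{\ell/2}}{\sigma^n}\int f\,d\mu^{*n}=\int f\psi_0\,dm_G\qquad\text{for all }f\in C_c(G).
\end{equation}
Its weaker counterpart on $X$ asserts that
\begin{equation}\label{LLTX}
\lim_{n\to\infty}\frac{n^{\ell/2}}{\sigma^n}\int f(g.x_0)\,d\mu^{*n}(g)=\int f(g.x_0)\psi_0(g)\,dm_G(g)
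\end{equation}
for all $f\in C_c^\infty(X)$ and $x_0\in X$.

Bougerol \cite{Bougerol} proved \eqref{LLTG} under a regularity assumption with respect to Haar measure, which excludes finitely supported measures. Kogler \cite{Kogler} proved \eqref{LLTX} whenever the operator $S_0=\rho_0(\mu)$ is quasicompact, where $\rho_0$ is the Koopman representation on $L^2(\Omega)$. By the work of Bourgain \cite{Bourgain} and Boutonnet--Ioana--Salehi Golsefidy \cite{BISG}, this covers certain finitely supported measures. In \cite{Kogler} it is stated as a conjecture that \eqref{LLTG}, and hence \eqref{LLTX}, holds for every non-degenerate measure with finite second moment. As far as we know, the conjecture was open for every $G$, and \eqref{LLTG} had not been decided for any finitely supported non-degenerate measure.

Our main result disproves the conjecture. In Section~\ref{Notation} we fix a basis of the Lie algebra, which gives a meaning to having algebraic entries. We also fix $a,u\in P$ with algebraic entries, such that $u$ is a regular unipotent element and $aua^{-1}=u^2$. Let $\mu_0$ be the uniform measure on $\{e,a^{\pm1},u^{\pm1}\}$.

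\begin{theorem}(Failure of the local limit theorem)\label{Main}
Let $\mu_1$ be a symmetric, finitely supported probability measure on $G$ with algebraic entries, not supported on $P$. For all sufficiently small $\eps>0$, the measure $\mu=(\mu_0+\eps\mu_1)/(1+\eps)$ has the following properties.
\begin{enumerate}[(i)]
\item The sequence $\sigma^{-n}\mu^{*n}(P)$ converges to a positive limit.
\item $\sum_n\sigma^{-n}\langle S_0^n1,1\rangle<\infty$. In particular, $\sigma$ is not an eigenvalue of $S_0$.
\item There are no numbers $a_n>0$ for which $a_n\mu^{*n}$ converges vaguely to a non-zero measure with a continuous density.
\end{enumerate}
Since $\mu_1$ can be chosen non-degenerate, the conjecture is false for every $G$.
\end{theorem}

For example, in $G=\PSL_2(\R)$ one may take
\begin{equation}\label{Example}
u:x\mapsto x+1,\qquad a:x\mapsto2x,\qquad\mu_1=\text{the Dirac mass at }x\mapsto-1/x.
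\end{equation}
These three maps generate a dense subgroup. The next theorem shows that the hypothesis of quasicompactness cannot be dropped on $X$ either. In higher rank, even the conjectured power of $n$ is wrong.

\begin{theorem}(Failure on the symmetric space)\label{MainX}
Let $\mu$ be as in Theorem~\ref{Main}, with $\eps$ sufficiently small.
\begin{enumerate}[(i)]
\item If $d\geq2$, then $\limsup_n n^{(\ell-1)/2}\sigma^{-n}\mu^{*n}(Z)>0$ for some compact $Z\subset G$.
\item In the example \eqref{Example}, $\limsup_n n^{3/2}\sigma^{-n}\mu^{*n}(Z)>0$ for some compact $Z\subset G$ whose image in $X$ has volume zero.
\end{enumerate}
In both cases \eqref{LLTX} fails.
\end{theorem}

When $S_0$ is quasicompact, on the other hand, the conclusion of \cite{Kogler} can be strengthened to the full statement \eqref{LLTG}.

\begin{theorem}(Local limit theorem on the group)\label{Positive}
Let $\mu$ be symmetric and non-degenerate with finite second moment, and let $S_0$ be quasicompact. Then \eqref{LLTG} holds with $\psi_0(g)=c_\mu\langle\eta,\rho_0(g)\eta\rangle$, where $c_\mu>0$ and $\eta$ is the positive unit $\sigma$-eigenfunction of $S_0$.
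\end{theorem}

So the validity of \eqref{LLTG} depends on the weights of $\mu$ and not only on its support.

\begin{corollary}(Phase transition)\label{Phase}
Let $G$ be simple. There is a symmetric, finitely supported, non-degenerate measure $\mu_1$ such that $(1-t)\mu_0+t\mu_1$ violates \eqref{LLTG} for all small $t>0$ and satisfies \eqref{LLTG} for all $t$ close to $1$.
\end{corollary}

We fall short of an exact criterion. For symmetric, compactly supported, non-degenerate measures, quasicompactness is sufficient for \eqref{LLTG}, and by Proposition~\ref{Necessary} it is necessary that $\sigma$ be an eigenvalue of $S_0$. We do not decide the case in between. We also do not treat non-symmetric measures.

Section~\ref{NotationOutline} fixes notation and describes the proofs, and Section~\ref{Prelim} contains preliminary estimates. Theorems~\ref{Main} and~\ref{MainX} are proved in Section~\ref{Failure}. Theorem~\ref{Positive} and Corollary~\ref{Phase} are proved in Section~\ref{Group}, which can be read independently of Section~\ref{Failure}.

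\section{Notation and Outline}\label{NotationOutline}

\subsection{Notation}\label{Notation}
Let $G=KAN$ be an Iwasawa decomposition and $P=MAN$. Let $o\in X$ and $\omega_0\in\Omega$ be the base points. We write $\Pi$ for the set of simple restricted roots, $\delta$ for the half sum of the positive roots and $\kappa$ for the Cartan projection. The boundary carries a $K$-invariant Riemannian metric and the $K$-invariant probability measure $m_\Omega$. The spherical principal series on $L^2(\Omega)$ is denoted $\rho_r$, $r\in\mathfrak a^*$, and its Plancherel measure is $\sph$; see \cite{Helgason}. We put $S_r=\rho_r(\mu)$ and $\Xi(g)=\langle\rho_0(g)1,1\rangle$. The notation $x\ll y$ means $|x|\le Cy$, and the constants $C,c>0$ may change from line to line.

Since $P$ is amenable, $\|S_0\|=\sigma$ (see \cite{Guivarch}), and $\|\lambda_G(\xi)\|=\xi(P)$ for every finite positive measure $\xi$ on $P$. Hence
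\begin{equation}\label{Amenable}
\mu^{*n}(P)\le\sigma^n.
\end{equation}
The spectral theorem for $\lambda_G(\mu)$, applied to vectors in $C_c(G)$, shows that
\begin{equation}\label{Radius}
\text{if }\mu^{*n}(B)\le z^{n+o(n)}\text{ for every compact }B\subset G,\text{ then }\sigma\le z.
\end{equation}

Fix a basis of $\mathfrak g$ that has real algebraic structure constants and is adapted to the decomposition $\mathfrak g=\mathfrak m\oplus\mathfrak a\oplus\bigoplus_\alpha\mathfrak g_\alpha$. Such a basis exists because $\mathfrak g$ is defined over $\mathbb Q$ and this decomposition can be carried out over any real closed field. An element $g$ has \emph{algebraic entries} if the matrix $\Ad(g)$ does. These elements form a countable dense subgroup, and finitely many of them already generate a dense subgroup \cite{BG}. For each $\alpha\in\Pi$ choose a basis vector $Y_\alpha\in\mathfrak g_\alpha$, and let $H_0\in\mathfrak a$ satisfy $\alpha(H_0)=1$ for all $\alpha\in\Pi$. We set
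\[
Y=\sum_{\alpha\in\Pi}Y_\alpha,\qquad u=\exp Y,\qquad a=\exp(H_0\log2).
\]

In Sections~\ref{Prelim} and~\ref{Failure} the measure $\mu_1$ is fixed. Constants may depend on $G$ and $\mu_1$, but not on $\eps$. Let $\Gamma$ be the group generated by the supports of $\mu_0$ and $\mu_1$, let $|x|$ be the corresponding word length, and put $\Lambda=\Gamma\cap P$. Let $D_W\subset\Omega$ be the open ball of radius $e^{-W}$ about $\omega_0$ and $E_W$ its complement. A subset of $\Omega$ also denotes the operator of multiplication by its indicator function. In Sections~\ref{Geometry}, \ref{HardySection} and~\ref{Failure}, the letter $\pi$ stands for either of two representations of $\Gamma$: the restriction of $\rho_0$, or the permutation representation on $\ell^2(\Gamma\omega_0)$ with standard basis $(\one_\omega)$.

For Theorem~\ref{Positive} we use the symmetric case of Kogler's theorem.

\begin{theorem}(Theorem 1.1 of \cite{Kogler})\label{Kog}
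Under the hypotheses of Theorem~\ref{Positive}, $\sigma$ is a simple isolated eigenvalue of $S_0$ with an almost everywhere positive unit eigenfunction $\eta$. Moreover \eqref{LLTX} holds with $\psi_0(g)=c_\mu\langle\eta,\rho_0(g)\eta\rangle$ for some $c_\mu>0$.
\end{theorem}

\subsection{Outline of Proofs}
The measure $\mu_0$ lives on $P$, so functions concentrated very close to $\omega_0$ are almost invariant under it. We show that after a small perturbation the norm of $S_0$ is still determined by such functions, which means that it is determined by the exact returns of the walk to $P$.

We cut a trajectory into stays in cosets of $\Lambda$ and steps between cosets. By a Hardy inequality, a stay whose endpoints lie in $E_W$ has a Green operator of norm $O(W^4)$. This is large, but only logarithmic in the distance to $\omega_0$. By Liouville's inequality, a trajectory that leaves $D_W$ and comes back to it, without returning to the same coset, has length $\gg W$. The contribution of such trajectories is much smaller than the losses from the Hardy inequality. An induction on scales combines these two facts (Proposition~\ref{Multi}). It needs a tail bound for the time of first return to $\Lambda$. That bound follows from the same proposition, applied in $\ell^2(\Gamma\omega_0)$, by a second induction (Lemma~\ref{Tails}).

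For Theorem~\ref{Positive} we show that $\mu^{*n}*f$ concentrates far from the walls of the Weyl chamber. There the left action of $G$ on itself is approximated by its action on $G/N$, where only principal series occur. This reduces the problem to spherical analysis.

\subsection{Relation to Other Work}
On free products and relatively hyperbolic groups, a walk whose spectral radius is governed by a parabolic subgroup is called spectrally degenerate. The phenomenon goes back to Cartwright \cite{Cartwright}; see \cite{DPT} for recent results. We borrow from that theory the first return measure at the spectral radius. Our groups $\Gamma$ have no such structure, and we have to control returns to compact subsets of $G$ rather than to the identity.

The induction on scales is in the spirit of Fr\"ohlich--Spencer \cite{FS}. The exponent $3/2$ in Theorem~\ref{MainX}(ii) is that of centered walks on the affine group \cite{LPP}. The passage to $G/N$ is an elementary form of Harish-Chandra's constant term. Lemma~\ref{Twisted} extends \cite[Lemma 4.1]{Kogler}, and its proof uses a standard device from the theory of strongly ergodic actions \cite{Schmidt}.

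\section{Preliminary Results}\label{Prelim}

\subsection{Geometry Near the Fixed Point}\label{Geometry}

\begin{lemma}\label{Geo}
There is a constant $C$ such that the following hold for $W\geq1$.
\begin{enumerate}[(i)]
\item If $x\in\Lambda$, then $xE_W\subset E_{W+C|x|}$.
\item If $x\in\Gamma\setminus\Lambda$, then $x\omega_0\in E_{C|x|}$. If moreover $|x|\le W/C$, then $xD_W\subset E_W$.
\item For every $\omega\in\Omega$ there are at most $e^{CW}$ integers $j$ with $u^j\omega\in E_W$.
\end{enumerate}
\end{lemma}

\begin{proof}
Each $x\in\Gamma$ is $e^{C|x|}$-bi-Lipschitz on $\Omega$, which gives (i). If $x\notin\Lambda$, then the block $\mathfrak n\to\mathfrak g/\mathfrak n$ of $\Ad(x)$ has a non-zero entry. This entry lies in a fixed number field, and its denominator and conjugates are at most $e^{C|x|}$. By Liouville's inequality its modulus is at least $e^{-C|x|}$. Thus $\dist(x\omega_0,\omega_0)\geq e^{-C|x|}$, and (ii) follows using the Lipschitz bound.

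For $\omega=gP$, let $v_\omega$ span the line $\bigwedge^{\dim\mathfrak n}\Ad(g)\mathfrak n$. Put $h(\omega)=\|Yv_\omega\|/\|v_\omega\|$, using a $K$-invariant Euclidean norm. Suppose that $h(\omega)=0$, and write $\omega=nw\omega_0$ with $n\in N$ and $w$ in the Weyl group. Then $\Ad(n^{-1})Y\in\Ad(w)\mathfrak p$. This vector has a non-zero component in every simple root space, so $w$ is trivial. Hence the analytic function $h^2$ vanishes only at $\omega_0$. By the \L ojasiewicz inequality \cite[Theorem 6.4]{BM}, $h\geq e^{-CW}$ on $E_W$.

The coordinates $p_i$ of $p(t)=e^{tY}v_\omega$ are polynomials of bounded degree, and $h(e^{tY}\omega)=\|p'(t)\|/\|p(t)\|$. If $t$ has distance at least $s$ from all complex roots of the non-zero $p_i$, then $|p_i'(t)|\ll|p_i(t)|/s$ for all $i$. Taking $s$ to be a large multiple of $e^{CW}$ proves (iii).
\end{proof}

\subsection{Hardy and Nash Inequalities}\label{HardySection}

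\begin{lemma}\label{Hardy}
Let $\nu\geq\mu_0/2$ be a symmetric measure on $\Lambda$ of mass at most $1$. The following hold with constants independent of $\nu$.
\begin{enumerate}[(i)]
\item $\|\sum_{k\geq0}E_W\pi(\nu)^kE_W\|\ll W^4$ for $W\geq1$.
\item $\|\pi(\nu)^n\one_\omega\|_2\ll e^{-cn^{1/5}}$ for $\omega\in\Gamma\omega_0\setminus\{\omega_0\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\mathcal E(\varphi)=\langle(1-\pi(\nu))\varphi,\varphi\rangle$, so that $\mathcal E(\varphi)\geq\frac12\sum_x\nu(x)\|\varphi-\pi(x)\varphi\|^2$. Let $A_k=2^{-k}\sum_{0\le j<2^k}\pi(u^j)$. As $u^{2^k}=a^kua^{-k}$, we have
\begin{equation}\label{Telescope}
A_k-A_{k+1}=\tfrac12A_k\big(1-\pi(u^{2^k})\big),\qquad\|\varphi-\pi(u^{2^k})\varphi\|\ll(k+1)\,\mathcal E(\varphi)^{1/2}.
\end{equation}
By Cauchy--Schwarz and Lemma~\ref{Geo}(iii), $\|E_WA_k\|^2\le\min(1,e^{CW}2^{-k})$. Summing \eqref{Telescope} over $k\geq0$ gives $\|E_W\varphi\|\ll W^2\mathcal E(\varphi)^{1/2}$. Therefore $\|E_W(\zeta-\pi(\nu))^{-1}E_W\|\ll W^4$ for $\zeta>1$, and (i) follows by monotone convergence.

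By Lemma~\ref{Geo}(iii), $\langle u\rangle$ acts freely on $\Omega\setminus\{\omega_0\}$. Hence $\varphi_n=\pi(\nu)^n\one_\omega$ satisfies $\|A_k\varphi_n\|_2\le2^{-k/2}$. Then \eqref{Telescope} gives $\|\varphi_n\|_2\le2^{-k/2}+Ck^2\mathcal E(\varphi_n)^{1/2}$ for $k\geq1$. Since $\nu(e)\geq1/10$, we also have $\|\varphi_n\|_2^2-\|\varphi_{n+1}\|_2^2\gg\mathcal E(\varphi_n)$. So each step multiplies $\|\varphi_n\|_2^2$ by at most $1-ck^{-4}$, as long as $\|\varphi_n\|_2\geq2^{1-k/2}$. Choosing $k=\lceil n^{1/5}\rceil$ proves (ii).
\end{proof}

\subsection{A Necessary Condition}

\begin{proposition}\label{Necessary}
Let $\mu$ be symmetric with compact support. Suppose that $a_n\mu^{*n}\to\psi\,dm_G$ vaguely, where $a_n>0$ and $\psi\neq0$ is continuous. Then $\inf_n\sigma^{-2n}\langle S_0^{2n}1,1\rangle>0$, and $\sigma$ is an eigenvalue of $S_0$.
\end{proposition}

\begin{proof}
Let $R$ be the right regular representation and $f\in C_c(G)$. The positive definite functions $h\mapsto a_{2n}\langle R(h)\lambda_G(\mu)^nf,\lambda_G(\mu)^nf\rangle$ converge locally uniformly. Their limit tends to $\psi$ as $f$ runs through an approximate identity. Thus $\psi(g)=\langle\tau(g)v,v\rangle$ for a tempered representation $\tau$ with cyclic vector $v$.

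Comparing $\mu*a_n\mu^{*n}$ with $a_{n+1}\mu^{*(n+1)}$ shows that $a_n/a_{n+1}$ has a limit $z>0$, and that $\mu*\psi=z\psi$. Hence $\tau(\mu)v=zv$, and $z\geq\sigma$ by \eqref{Radius}. Let $v_K=\tau(m_K)v$. As $\psi\geq0$ and $\psi(e)>0$, we have $\langle v_K,v\rangle=\int_K\psi\,dm_K>0$. By \cite[Theorem 2]{CHH}, a $K$-fixed vector of a tempered representation satisfies $|\langle\tau(g)v_K,v_K\rangle|\le\Xi(g)\|v_K\|^2$. Therefore
\[
\|v_K\|^2\langle S_0^{2n}1,1\rangle\geq\|\tau(\mu)^nv_K\|^2\geq\sigma^{2n}\langle v_K,v\rangle^2/\|v\|^2.
\]
By the spectral theorem, $S_0$ has an eigenfunction with eigenvalue $\pm\sigma$. Its absolute value is a $\sigma$-eigenfunction.
\end{proof}

\section{Failure of the Local Limit Theorem}\label{Failure}

\subsection{Chains}
We call a family $(\nu_t)_{t\geq1}$ of symmetric measures on $\Lambda$ \emph{admissible} if $\nu_t$ is supported on $\{|x|\le t\}$, $\nu_1\geq\mu_0/2$, and
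\begin{equation}\label{Admissible}
\sum_{t\geq n}\nu_t(\Lambda)\le n^{-3000}\qquad\text{for all }n\geq1.
\end{equation}
Lemma~\ref{Hardy} then applies to $\nu=\sum_t\nu_t$. All constants below are uniform over admissible families. No exponent has been optimized.

Fix an admissible family and a parameter $0<\theta\le1$. A \emph{move} is one of the following:
\begin{itemize}
\item a \emph{letter} $s\in\mathrm{supp}(\mu_1)\setminus\Lambda$, with duration $1$ and weight $\theta\mu_1(s)$;
\item a \emph{loop}, which is an element $\gamma\in\Lambda$ together with a duration $t\geq1$, with weight $\nu_t(\gamma)$.
\end{itemize}
A \emph{chain} is a finite, possibly empty, sequence of moves $x_1,\dots,x_k$. Its product is $x_k\cdots x_1$; durations add and weights multiply. A \emph{run} is a maximal block of consecutive loops. A \emph{joint} is a gap between two consecutive moves of which at least one is a letter. A chain is \emph{reduced} if no block of consecutive moves containing a letter has its product in $\Lambda$. Blocks of reduced chains are reduced. Reversing a chain and inverting its moves preserves its weight and the property of being reduced.

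Let $T_W$ be the weighted sum, over all reduced chains, of the operators $\pi(x_k)\cdots\pi(x_1)$ with $E_W$ inserted at every joint. Let $T_\infty$ be the same sum without insertions. These operators act on non-negative functions, and a priori their norms may be infinite. Enlarging the set of terms or removing an insertion can only increase the norm.

The chains without joints contribute at most $Q=\theta\pi(\mu_1)+\sum_k\pi(\nu)^k$, and $\|E_VQE_V\|\ll V^4$ by Lemma~\ref{Hardy}(i). Cutting every other chain at its first and last joint gives
\begin{equation}\label{Peel}
\|E_VT_WE_V\|\ll V^8\big(1+\|E_WT_WE_W\|\big)\qquad\text{for }V\geq W\geq1.
\end{equation}

\subsection{Induction on Scales}

\begin{proposition}\label{Multi}
There are $\theta_*>0$ and $W_1$, with $sD_{W_1}\subset E_{W_1}$ for every letter $s$, such that the following hold for $\theta\le\theta_*$ and every admissible family.
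\begin{enumerate}[(i)]
\item $\|E_WT_WE_W\|\ll W^{400}$ for all $W\geq1$, in both representations $\pi$.
\item In $\rho_0$, the indicator function $\varphi$ of $E_{W_1}$ satisfies $\langle T_\infty\varphi,\varphi\rangle<\infty$.
\end{enumerate}
\end{proposition}

The main estimate concerns chains that leave $D_W$ by a letter.

\begin{lemma}\label{Gain}
Let $W$ be sufficiently large, and put $V=W^4$, $D=D_W\cap E_V$ and $J=\log^2W$. Suppose that $\|E_WT_WE_W\|\le W^{100}$ for the parameter $\theta$, and let $\theta'<\theta$ satisfy $(\theta'/\theta)^J\le W^{-500}$. Let $R$ be the part of $T_W$, for the parameter $\theta'$, formed by the chains that begin with a letter. Then
\[
\|DRD\|\le W^{-300}.
\]
In $\rho_0$ we also have $\|DR^*\varphi\|\le W^{-300}$ whenever $0\le\varphi\le1_{E_V}$.
\end{lemma}

\begin{proof}
By \eqref{Peel}, $\|E_VT_WE_V\|\le W^{133}$ for the parameter $\theta$, and hence also for $\theta'$. Put $q=\lceil W^{1/3}\rceil$. We divide the chains in $R$ into four classes. For the first three we bound the contribution to $\|E_VRD\|$.

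\emph{(a) More than $J$ letters.} Replacing $\theta'$ by $\theta$, we see that the contribution is at most $W^{-500}W^{133}$.

Every other chain is read from the beginning until we meet either a loop of duration greater than $q$ or the $q$-th loop of a run. Any initial block of the chain that contains no loop of duration greater than $q$, and at most $q$ loops in each run, has a product $y$ with
\begin{equation}\label{Short}
y\notin\Lambda,\qquad|y|\le J(1+q^2)=o(W),\qquad yD_W\subset E_W.
\end{equation}
The last assertion is Lemma~\ref{Geo}(ii).

\emph{(b) We stop at a loop of duration $t>q$.} By \eqref{Short}, the block before this loop is a term of $E_WT_WD$. By Lemma~\ref{Geo}(i), the block after it is a term of $E_VT_WE_{W+Ct}$. By \eqref{Peel} and \eqref{Admissible}, the contribution is
\[
\ll W^{133}\sum_{t>q}\nu_t(\Lambda)(Vt)^8W^{100}\ll W^{265}q^{-2992}\le W^{-700}.
\]

\emph{(c) We stop at the $q$-th loop of a run, and its duration is at most $q$.} Let $\xi$ be the measure on $\Gamma$ given by the weighted products of the initial blocks up to and including this loop. By \eqref{Short}, the remaining block is a term of $E_VT_WE_W$. So the contribution is at most $W^{133}\|\pi(\xi)D_W\|$.

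If $y,y'\in\mathrm{supp}(\xi)$ and $y\Lambda\neq y'\Lambda$, then $yD_W$ and $y'D_W$ are disjoint, by Lemma~\ref{Geo}(ii) applied to $y^{-1}y'$. Hence
\[
\|\pi(\xi)D_W\|^2\le\sum_{y\Lambda\in\Gamma/\Lambda}\xi(y\Lambda)^2=\Big\|\sum_y\xi(y)\one_{y\omega_0}\Big\|_2^2.
\]
Now $\xi\le\nu^{*q}*\xi'$, where $\xi'$ comes from the moves before the last run. The measure $\xi'$ is supported outside $\Lambda$. Its mass is at most $q^J$, as one sees by counting the possible numbers of loops in the earlier runs. Lemma~\ref{Hardy}(ii) gives $\|\pi(\xi)D_W\|\ll q^Je^{-cq^{1/5}}$, which is smaller than any power of $W$.

\emph{(d) We never stop.} Then the product $y$ of the whole chain satisfies \eqref{Short}. So these chains contribute nothing to $DRD$. Their total weight is at most $2q^J$, and
\[
\|D_W\rho_0(y^{-1})1\|^2=m_\Omega(yD_W)\ll e^{C|y|-W}.
\]
So they contribute at most $e^{-W/3}$ to $\|DR^*\varphi\|$.
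\end{proof}

\begin{proof}[Proof of Proposition~\ref{Multi}]
Let $W_1$ be large, and put $W_{i+1}=W_i^4$ and $\theta_i=\theta_*(1+1/i)$. Then $\theta_{i+1}/\theta_i=1-(i+1)^{-2}$ and $\log W_i=4^{i-1}\log W_1$. So $(\theta_{i+1}/\theta_i)^{\log^2W_i}\le W_i^{-500}$ for all $i$. We prove by induction that
\begin{equation}\label{Induction}
\|E_{W_i}T_{W_i}E_{W_i}\|\le W_i^{100}\qquad\text{for the parameter }\theta_i.
\end{equation}
This implies (i) by monotonicity in $W$ and $\theta$.

For $i=1$, write a chain as an alternation of possibly empty runs and letters. By Lemma~\ref{Hardy}(i), the norm is at most $\sum_{j\geq0}\theta_1^j(CW_1^4)^{j+1}$. This is at most $W_1^{100}$ once $\theta_*$ is small in terms of $W_1$.

Assume \eqref{Induction} for $i$. Write $W=W_i$, $V=W_{i+1}$ and $D=D_W\cap E_V$, and use the parameter $\theta_{i+1}$. In each term of $E_VT_VE_V$, expand the insertion at every joint as $E_V=E_W+D$. Call a joint \emph{deep} if it receives $D$. Cutting at $k$ deep joints produces $k+1$ segments. Each of them is a term of $E_VT_WE_V$, an operator of norm at most $W^{133}$.

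At every deep joint, choose a side on which the adjacent move is a letter, and mark the segment on that side. There are at most $2^k$ patterns of such choices. A marked segment between two deep joints is a term of $DRD$ or of its adjoint. An inner segment is marked at most twice, and the first and last segments are marked at most once. So at least $j_k=\max(0,\lceil k/2\rceil-1)$ inner segments are marked. Since $k+1-j_k\le j_k+3$, Lemma~\ref{Gain} gives
\[
\|E_VT_VE_V\|\le\sum_{k\geq0}2^kW^{133(j_k+3)}W^{-300j_k}\ll W^{399}.
\]
As $V^{100}=W^{400}$, this completes the induction.

For (ii), note that $\langle(T_V-T_W)\varphi,\varphi\rangle$ is the sum of the terms with $k\geq1$ deep joints. By the second bound in Lemma~\ref{Gain}, a marked first or last segment now also contributes a factor $W^{-300}$. At least $\lceil k/2\rceil$ segments are marked, so
\[
\langle(T_V-T_W)\varphi,\varphi\rangle\le\sum_{k\geq1}2^kW^{133(\lceil k/2\rceil+1)}W^{-300\lceil k/2\rceil}\ll W^{-34}.
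\]
This is summable over $i$. Finally $\langle T_{W_i}\varphi,\varphi\rangle\to\langle T_\infty\varphi,\varphi\rangle$, because $\Gamma\omega_0$ is a null set.
\end{proof}

\subsection{The First Return Measure}
Put $\tilde\mu=\mu_0+\eps\mu_1$ and let $z\in[1,2]$. A \emph{walk} is a sequence $s_1,\dots,s_n$ in $\mathrm{supp}(\tilde\mu)$. Its weight is $z^{-n}\prod_i\tilde\mu(s_i)$, and its positions are $y_0=e$ and $y_i=s_i\cdots s_1$. For $\gamma\in\Lambda$, let $\nu_t^z(\gamma)$ be the total weight of the walks of length $t$ with $y_t=\gamma$ and $y_i\notin\Lambda$ for $0<i<t$. Reversing walks shows that $\nu^z_t$ is symmetric. Clearly $\nu_1^z\geq\mu_0/2$.

Every walk determines a reduced chain for this family, by a last exit decomposition. Follow the walk until its last visit to the coset $\Lambda y_0$, and cut this part at all its visits to that coset. The pieces are loops. The next step, if there is one, is a letter. Now repeat the procedure with the new coset. The cosets obtained in this way are distinct, so the chain is reduced. If $\eps\le\theta$, then the total weight of the walks that determine a given chain is at most the weight of that chain.

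\begin{lemma}\label{Tails}
Let $\eps$ be sufficiently small, $z\in[1,2]$ and $n_0\geq1$. If $\sum_{t\le n_0}\nu^z_t(\Lambda)\le1$, then
\[
\sum_{n\le t\le n_0}\nu_t^z(\Lambda)\le C\eps n^{-3000}\qquad\text{for }n\geq2,
\]
with $C$ independent of $z$ and $n_0$. In particular, the family $(\nu^z_t)_{t\le n_0}$, extended by zero, is admissible.
\end{lemma}

\begin{proof}
We use induction on $n_0$, the case $n_0=1$ being trivial. Form chains with the admissible family $\nu_t=\nu^z_t$, $t<n_0$, and the parameter $\theta=\theta_*/2\geq\eps$. We work in $\ell^2(\Gamma\omega_0)$. Let $U$ be the weighted sum of the vectors $\one_{y\omega_0}$, where $y$ runs over the products of the reduced chains that begin with a letter. Let $U_n$ be the part of $U$ coming from durations in $[n,2n)$.

A walk counted by $\nu^z_t$, $2\le t\le n_0$, gives such a chain of duration $t-1$, followed by a letter. So it suffices to show that
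\begin{equation}\label{Goal}
\langle U_n,\pi(\mu_1)\one_{\omega_0}\rangle\ll n^{-3000}.
\end{equation}
The factor $\eps$ in the lemma then comes from the final letter. The constant in \eqref{Goal} will depend only on admissibility, so the induction closes for small $\eps$. For bounded $n$ the sum $U_n$ has bounded total weight, so we may assume that $n$ is large.

By Lemma~\ref{Geo}(ii), a chain in $U_n$ keeps $\omega_0$ inside $E_{Cn}$ after its first move. By Proposition~\ref{Multi}(i), the blocks of moves after the first letter are therefore terms of an operator of norm $O(n^{400})$. This remains true if $\theta$ is doubled. Put $J=\log^2n$. We distinguish three classes of chains.

\emph{(a) More than $J$ letters.} Doubling $\theta$, we see that these contribute $O(2^{-J}n^{400})$ to $\|U_n\|_2$.

\emph{(b) At most $J$ letters, and a run with at least $n^{1/10}$ loops.} There are at most $J(2n)^J$ choices for the number of letters and the numbers of loops in the runs. Fix one. The long run starts at a point different from $\omega_0$. The moves before it do not increase the $\ell^1$-norm, and those after it do not increase the $\ell^2$-norm. By Lemma~\ref{Hardy}(ii), this class contributes $O(J(2n)^Je^{-cn^{1/50}})$.

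Classes (a) and (b) are thus smaller than any power of $n$.

\emph{(c) The remaining chains.} These have at most $n^{1/5}$ moves, so they contain a loop of duration at least $n^{4/5}$. Cutting at this loop and using \eqref{Admissible}, we bound their contribution to $\|U_n\|_2$ by $O(n^{800-2400})$. Summing all three classes over dyadic $n$ yields
\begin{equation}\label{Bubble}
\|U\|_2\ll1.
\end{equation}

It remains to prove \eqref{Goal} for class (c). Such a chain contains either two loops of duration at least $n^{4/5}/2$, or one loop of duration at least $n/2$. In the first case, cutting at both loops gives the bound $O(n^{1200-4800})$.

In the second case, append the final letter, so that the total product lies in $\Lambda$, and cut at the long loop. The part before the loop is a term of $U$. The reversal of the part after the loop is also a term of $U$. Indeed, if a block containing the final letter had its product in $\Lambda$, then so would the complementary initial block, which contains the first letter. By \eqref{Bubble} and \eqref{Admissible}, the contribution is at most
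\[
\theta^{-1}\sum_{t\geq n/2}\langle\pi(\nu_t)U,U\rangle\ll n^{-3000}.\qedhere
\]
\end{proof}

\subsection{Proof of Theorem~\ref{Main}}
For each $n_0$, the mass $\sum_{t\le n_0}\nu^z_t(\Lambda)$ is continuous in $z$. It is at least $1$ at $z=1$. At $z=1+\eps$ it is a probability, and so it is at most $1$. Choose $z(n_0)\in[1,1+\eps]$ at which it equals $1$, and let $z$ be a limit point of $z(n_0)$. The bound of Lemma~\ref{Tails} is uniform in $n_0$. Hence $\nu_t=\nu^z_t$ satisfies
\begin{equation}\label{Critical}
\sum_{t\geq1}\nu_t(\Lambda)=1,\qquad\sum_{t\geq n}\nu_t(\Lambda)\ll\eps n^{-3000}\quad(n\geq2).
\end{equation}
In particular, this family is admissible.

Let $(\gamma_i,t_i)$ be independent random pairs with $\Prob(\gamma_i=\gamma,\,t_i=t)=\nu_t(\gamma)$. Cutting a walk at its visits to $\Lambda$ gives
\begin{equation}\label{Renewal}
z^{-n}\tilde\mu^{*n}(\gamma)=\sum_{k\geq0}\Prob(\gamma_k\cdots\gamma_1=\gamma,\ t_1+\dots+t_k=n)\qquad(\gamma\in\Lambda).
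\end{equation}
The variable $t_1$ has finite mean and equals $1$ with positive probability. By the renewal theorem, $z^{-n}\tilde\mu^{*n}(P)\to1/\mathbb E t_1>0$. By \eqref{Amenable}, it follows that $\sigma\geq z/(1+\eps)$.

The last exit decomposition and Proposition~\ref{Multi}(ii) give
\[
\sum_nz^{-n}\langle\rho_0(\tilde\mu)^n\varphi,\varphi\rangle\le\langle T_\infty\varphi,\varphi\rangle<\infty.
\]
There is at least one letter $s$, and $D_{W_1}\subset s^{-1}E_{W_1}$. So $1\ll_\eps\varphi+\rho_0(\tilde\mu)\varphi$, and we deduce that $\sum_nz^{-n}\int\Xi\,d\tilde\mu^{*n}<\infty$. Since $\Xi$ is positive and continuous, \eqref{Radius} gives $\sigma\le z/(1+\eps)$.

Thus $z^{-n}\tilde\mu^{*n}=\sigma^{-n}\mu^{*n}$, which proves (i) and the convergence in (ii). A unit $\sigma$-eigenfunction $\eta$ would give $\langle S_0^{2n}1,1\rangle\geq\sigma^{2n}\langle|\eta|,1\rangle^2$, so there is none. Part (iii) follows from Proposition~\ref{Necessary}.\qed

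\begin{remark}
A small absolutely continuous component does not restore \eqref{LLTG}. Let $\xi$ be a bi-$K$-invariant probability measure with density in $C_c(G)$. Then $\rho_0(\xi)=c\langle\,\cdot\,,1\rangle1$. If $F$ is the sum in (ii), the corresponding sum for $\mu+t\xi$ is $\sum_j(tc/\sigma)^jF^{j+1}$, which is finite for small $t$. So $\|\lambda_G(\mu+t\xi)\|=\sigma$, and Proposition~\ref{Necessary} applies to the normalized measure. In \cite{Kogler}, Bougerol's theorem is quoted under the sole regularity assumption that some convolution power is non-singular. That formulation therefore needs a further condition on the singular part. We make no use of Bougerol's theorem, and Theorem~\ref{Kog} is not affected.
\end{remark}

\subsection{Proof of Theorem~\ref{MainX}}
Write $\gamma\in\Lambda$ as $n(\gamma)m(\gamma)e^{H(\gamma)}\in NMA$. Then $H$ is a homomorphism, $|H(\gamma)|\ll|\gamma|$ and $\|\log n(\gamma)\|\le e^{C|\gamma|}$. The random walk $\Sigma_k=H(\gamma_1)+\dots+H(\gamma_k)$ in $\mathfrak a$ is symmetric with finite variance. For $R,L\geq1$ put
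\[
\xi_L=\sum_{L/R\le n\le RL}\sigma^{-n}\mu^{*n},\qquad B_L=\{\gamma\in\Lambda:\|\log n(\gamma)\|\le R,\ |H(\gamma)|\le R\sqrt L\}.
\]
Suppose that, for some fixed $R$ and $\beta$ and for arbitrarily large $L$,
\begin{equation}\label{Mass}
\xi_L(B_L)\gg L^{1-\beta}.
\end{equation}
Divide $B_L$ into $O(L^{d/2})$ cells, on each of which $H$ varies by at most $1$. If $\gamma$ and $\gamma'$ lie in the same cell, then $\gamma\gamma'^{-1}$ lies in a compact set $Z\subset\overline\Lambda$ that does not depend on $L$. As $\xi_L$ is symmetric, Cauchy--Schwarz gives $\xi_L*\xi_L(Z)\gg L^{2-2\beta-d/2}$. The measure $\xi_L*\xi_L$ is a sum of $O(L^2)$ measures $\sigma^{-n}\mu^{*n}$ with $n\asymp L$. Hence
\begin{equation}\label{Lower}
\limsup_{n\to\infty}n^{2\beta+d/2}\sigma^{-n}\mu^{*n}(Z)>0.
\end{equation}

(i) We prove \eqref{Mass} with $\beta=3/4$. This suffices, since $d\geq2$ implies $p\geq2$ and so $3/2+d/2\le(\ell-1)/2$.

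The function $y(H)=\min_{\alpha\in\Pi}(-\alpha(H))$ is superadditive. By \eqref{Critical}, as $\eps\to0$ the covariance of $H(\gamma_1)$ tends to a non-zero covariance supported on the line $\R H_0$. For the limiting Brownian motion $B$, the reflection principle gives
\[
\Prob\big(\min\nolimits_{t\le1}y(B_t)>-1/b,\ y(B_1)>2\big)\gg1/b\qquad(b\geq1).
\]
Fix an integer $b\geq2$ for which this probability exceeds $2b^{-3/2}$. The event is open in path space. Apply Donsker's theorem and \eqref{Critical}. For $\eps$ small and $R'$, $L$ large, we find that with probability at least $b^{-3/2}$ the following hold for all $k\le L$:
\[
y(\Sigma_k)>-\frac{\sqrt L}b,\quad y(\Sigma_L)>2\sqrt L,\quad|\Sigma_k|\le R'\sqrt L,\quad t_k\le L^{1/4},\quad\sum_{i\le L}t_i\le R'L.
\]
Require this of consecutive blocks of lengths $L_j=b^{2j}$, $j_0\le j\le j_1$. Precede them by a fixed number of steps equal to $a^{-1}$, enough to make $y\geq2\sqrt{L_{j_0}}/b$. With $L=L_{j_1}$, the resulting event has probability $\gg L^{-3/4}$. On it, $y(\Sigma_k)\geq\sqrt{L_j}/b$ throughout the $j$-th block.

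Now $n(\gamma_1\cdots\gamma_k)$ is the product of the conjugates of the $n(\gamma_i)$ by elements of $Me^{\Sigma_{i-1}}$. The logarithms of these conjugates have norm at most $\exp(Ct_i-y(\Sigma_{i-1}))$, and on our event these norms have a bounded sum. So, for a suitable $R$ and each $k$ in the second half of the last block, $\gamma_1\cdots\gamma_k\in B_L$ and $t_1+\dots+t_k\in[L/R,RL]$. The order of the factors in \eqref{Renewal} is immaterial, so \eqref{Mass} follows.

(ii) Here $\Gamma\subset\mathrm{PGL}_2(\Z[1/2])$, so every element of $\Lambda$ has the form $x\mapsto2^sx+c$ with $s\in\Z$. The image of $\overline\Lambda$ in $X$ is thus a countable union of horocycles. By \eqref{Lower}, it suffices to prove \eqref{Mass} with $\beta=1/2$.

Let $\tau_1<\tau_2<\cdots$ be the strict descending ladder times of the real walk $\Sigma_k$. We use the following classical facts \cite[Chapters XII, XIII and XVIII]{Feller}: $\Prob(\tau_1>k)\sim ck^{-1/2}$, the ratio $\tau_j/j^2$ converges in law to a positive random variable, and $\Sigma_{\tau_j}/j$ converges almost surely. The products of the $\gamma_i$ between consecutive ladder times are independent, identically distributed affine maps with ratio at most $1/2$. The translation part of the first is at most $\tau_1\exp(C\max_{i\le\tau_1}t_i)$ in modulus. It has a finite logarithmic moment, because
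\[
\Prob\big(\max\nolimits_{i\le\tau_1}t_i>x\big)\le\Prob(\tau_1>x^3)+x^3\,\Prob(t_1>x)\ll x^{-3/2}.
\]
So the translation parts of $\gamma_{\tau_j}\cdots\gamma_1$ form a tight sequence. Take $R$ and $L$ large and $j\in[\sqrt L,2\sqrt L]$. With probability at least $1/2$ we then have $\gamma_{\tau_j}\cdots\gamma_1\in B_L$ and $t_1+\dots+t_{\tau_j}\in[L/R,RL]$. Summing over $j$ in \eqref{Renewal} proves \eqref{Mass}.

Finally, \eqref{LLTX} would imply that $n^{\ell/2}\sigma^{-n}\mu^{*n}(Z)$ is bounded for every compact $Z$, and that it tends to $0$ if $Z.o$ has volume zero. So \eqref{LLTX} fails in both cases.\qed

\section{Proof of the Local Limit Theorem on the Group}\label{Group}

In this section $\mu$ satisfies the hypotheses of Theorem~\ref{Positive}, and constants may depend on $\mu$. For real-valued $f\in C_c^\infty(G)$ put
\[
v_n(f)=n^{\ell/4}\sigma^{-n}\lambda_G(\mu)^nf\in L^2(G).
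\]
By Theorem~\ref{Kog}, $\mu^{*n}(B)\ll_B\sigma^nn^{-\ell/2}$ for compact $B$. So $v_n(f)$ is bounded in $L^2(G)$. We have $\langle\lambda_G(g)f,f'\rangle=\int f(x)f'(gx)\,dm_G(x)$. Integrating \eqref{LLTX} over $x_0$ therefore gives, for right $K$-invariant $f$ and $f'$,
\begin{equation}\label{Spherical}
\langle v_n(f),v_n(f')\rangle\to2^{-\ell/2}c_\mu\langle\rho_0(f)^*\eta,\rho_0(f')^*\eta\rangle.
\end{equation}
Our task is to remove the invariance assumption.

\subsection{Spectral Properties of the Principal Series}
For an irreducible unitary representation $\chi$ of $MA$, let $\pi_\chi$ be the representation of $G$ unitarily induced from $P$.

\begin{lemma}\label{Twisted}
If $\chi$ is non-trivial, then $\|\pi_\chi(\mu)\|<\sigma$. Moreover $-\sigma\notin\mathrm{spec}(S_0)$.
\end{lemma}

\begin{proof}
Realize $\pi_\chi$ on $L^2(\Omega,\mathbb C^k)$ as $\rho_0$ twisted by a unitary cocycle $c(g,\omega)$. Then $|\pi_\chi(\mu)v|\le S_0|v|$, so $\|\pi_\chi(\mu)\|\le\sigma$. Suppose that there are unit vectors $v_i$ with $\langle\pi_\chi(\mu)v_i,v_i\rangle\to\pm\sigma$. As $\sigma$ is a simple isolated eigenvalue of $S_0$, we have $|v_i|\to\eta$. So we may assume that $v_i=\eta e_i$ with $|e_i|=1$. For the measure $d\mathcal P=\eta(\omega)(\rho_0(g)\eta)(\omega)\,d\mu(g)\,dm_\Omega(\omega)$ we have
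\begin{equation}\label{Dirichlet}
\int|e_i(\omega)\mp c(g,\omega)e_i(g^{-1}\omega)|^2\,d\mathcal P=2\big(\sigma\mp\langle\pi_\chi(\mu)v_i,v_i\rangle\big)\to0.
\end{equation}
Hence the scalar function $F(\omega)=\langle e_i(\omega),e_j(\omega)\rangle$ satisfies
\[
\langle(\sigma-S_0)\eta F,\eta F\rangle=\tfrac12\int|F(\omega)-F(g^{-1}\omega)|^2\,d\mathcal P\to0\qquad(i,j\to\infty).
\]
So $F$ is close in $L^2(\eta^2m_\Omega)$ to its mean, which is $\langle v_i,v_j\rangle$. If $v_i\to0$ weakly, this produces $k+1$ almost orthogonal unit vectors in $\mathbb C^k$, which is impossible.

Thus a subsequence has a non-zero weak limit, and this limit is an eigenvector for $\pm\sigma$. After normalization it has the form $\eta e$ with $|e|=1$, and the integral in \eqref{Dirichlet} vanishes for $e$. The action of $G$ on measurable sections is continuous in measure. So every $g\in\mathrm{supp}(\mu)$ maps $e$ to $\pm e$, with the given sign. Since $\mu$ is non-degenerate and $G$ is connected, the sign is $+$ and $e$ is $G$-invariant. Hence $\chi$ is trivial.
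\end{proof}

\subsection{Escape from the Walls}
Put $G_T=\{g\in G:\min_{\alpha\in\Pi}\alpha(\kappa(g))\le T\}$.

\begin{lemma}\label{Walls}
Let $f_0\in C_c^\infty(X)$ be real-valued and $w_n=v_n(f_0)$. Then $\int_{G_T}w_n^2\,dm_G\to0$ for every $T$.
\end{lemma}

\begin{proof}
Let $\Delta$ be the Laplacian on $X$, and define $b_\omega$ by $e^{-b_\omega(g.o)}=(\rho_0(g)1)(\omega)$. Then $|\nabla b_\omega|=|\delta|$ and $\Delta b_\omega=2|\delta|^2$. Integration by parts gives, for every $\omega$,
\[
\int_X|\nabla w_n+w_n\nabla b_\omega|^2=-\big\langle v_n\big((\Delta+|\delta|^2)f_0\big),v_n(f_0)\big\rangle.
\]
The right-hand side tends to $0$ by \eqref{Spherical}, because $\Delta+|\delta|^2$ annihilates the function $g.o\mapsto\rho_0(g)1$. Comparing two boundary points, we obtain $\int_Xw_n^2h\to0$, where
\[
h(g.o)=\iint|\nabla b_{g^{-1}\omega}(o)-\nabla b_{g^{-1}\omega'}(o)|^2\,dm_\Omega(\omega)\,dm_\Omega(\omega').
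\]
It remains to see that $h$ is bounded below on $G_T$. The map $\omega\mapsto\nabla b_\omega(o)$ is continuous and injective, as $\delta$ is regular. So it suffices to show that no limit of the measures $g^{-1}m_\Omega$, $g\in G_T$, is a Dirac mass.

By the Cartan decomposition, we need only consider $e^Hm_\Omega$ with $H\in\mathfrak a^+$ and $\alpha(H)\le T$ for some $\alpha\in\Pi$. Identify the open Bruhat cell with $\bar{\mathfrak n}$. There $e^H$ acts linearly, and along a subsequence it converges to a non-zero linear map. The image of $m_\Omega$ under such a map is not a Dirac mass.
\end{proof}

\subsection{Transfer to $G/N$}

\begin{lemma}\label{Transfer}
For real-valued $f\in C_c^\infty(G)$, the functions $v_n=v_n(f)$ satisfy
\[
\|\lambda_G(\mu)v_n-\sigma v_n\|\to0,\qquad\|\lambda_G(m_K)v_n\|^2-\langle\eta,1\rangle^2\|v_n\|^2\to0.
\]
\end{lemma}

\begin{proof}
Let $\xi$ be the spectral measure of $f$ for $\lambda_G(\mu)/\sigma$. Then
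\[
\int t^{2n}(1-t^2)\,d\xi(t)\ll\frac1n\int t^{2\lfloor n/2\rfloor}\,d\xi(t)\ll n^{-1-\ell/2}.
\]
Hence
\begin{equation}\label{AlmostMax}
\sigma^2\|v_n\|^2-\|\lambda_G(\mu)v_n\|^2\to0.
\end{equation}
Choose a non-negative $f_0\in C_c^\infty(X)$ that is large on a large ball, and put $w_n=v_n(f_0)$. For $y$ near $e$ we then have
\begin{equation}\label{Dominate}
|v_n|\le w_n,\qquad|v_n(xy)-v_n(x)|\le\dist(y,e)\,w_n(x),
\end{equation}
since these inequalities hold for $f$ and $f_0$ and are preserved by left convolution.

Let $\pi_N$ be the left action of $G$ on $L^2(G/N\times K)$, with $G$ acting on the first factor only. For $v\in L^2(G)$ define
\[
\mathcal Jv(ke^HN,k')=v(ke^Hk')\quad\text{if }\min_{\alpha\in\Pi}\alpha(H)\geq1,
\]
and $\mathcal Jv=0$ otherwise. The invariant measure on $G/N$ has density $e^{2\delta(H)}$. The Haar measure in Cartan coordinates has density $e^{2\delta(H)}\prod_{\alpha>0}(1-e^{-2\alpha(H)})^{\dim\mathfrak g_\alpha}$. So $\mathcal J$ is bounded and commutes with the left action of $K$. With matching normalizations, it asymptotically preserves the norm of every bounded sequence whose mass on each $G_T$ tends to $0$. By Lemma~\ref{Walls}, this applies to $v_n$, $\lambda_G(m_K)v_n$, $\lambda_G(\mu)v_n$ and their linear combinations.

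Fix $g\in G$ and write $g^{-1}k=k_1e^{H_1}n_1$, where $H_1$ and $n_1$ are bounded uniformly in $k$. Then
\[
g^{-1}ke^Hk'=k_1e^{H_1+H}k'\cdot y,\qquad y=k'^{-1}e^{-H}n_1e^Hk',
\]
and $y\to e$ uniformly as $\min_\alpha\alpha(H)\to\infty$. Use \eqref{Dominate} where $\min_\alpha\alpha(H)\geq T$, and Lemma~\ref{Walls} elsewhere. Letting $n$ and then $T$ tend to infinity gives $\|\mathcal J\lambda_G(g)v_n-\pi_N(g)\mathcal Jv_n\|\to0$. By dominated convergence, the same holds with $\mu$ in place of $g$. Thus $F_n=\mathcal Jv_n$ satisfies \eqref{AlmostMax} for $\pi_N$, and it suffices to prove the lemma for $F_n$ and $\pi_N$.

The group $MA$ acts unitarily on the right on $L^2(G/N)$. This action decomposes $\pi_N$ into a direct integral of multiples of the $\pi_\chi$, $\chi\in\widehat{MA}$. We have $ke^Hyk'=ke^Hk'\cdot k'^{-1}yk'$. So \eqref{Dominate} and Lemma~\ref{Walls} show that all $y\in MA$ with $\dist(y,e)\le t$ move $F_n$ by at most $O(t)+o(1)$. By the Riemann--Lebesgue lemma, the spectral measures of $F_n$ on $\widehat{MA}$ are tight.

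The norm $\|\pi_\chi(\mu)\|$ is continuous in $\chi$ and at most $\sigma$. By \eqref{AlmostMax} and Lemma~\ref{Twisted}, these spectral measures therefore concentrate at the trivial character. Near it we have $\pi_\chi=\rho_r$, and $\|S_r-S_0\|\to0$ as $r\to0$. Moreover $\|S_0|_{\eta^\perp}\|<\sigma$ by Lemma~\ref{Twisted}. Applying \eqref{AlmostMax} once more, we see that up to $o(1)$ all components of $F_n$ are multiples of $\eta$ and have $r=o(1)$. Both assertions follow.
\end{proof}

\subsection{Proof of Theorem~\ref{Positive} and Corollary~\ref{Phase}}
The function $\lambda_G(m_K)v_n(f)$ is left $K$-invariant. The Plancherel formula on $X$ gives
\[
\|\lambda_G(m_K)v_n(f)\|^2=\frac{n^{\ell/2}}{\sigma^{2n}}\int_{\mathfrak a^*}\|\rho_r(f)^*S_r^n1\|^2\,d\sph(r).
\]
The Casimir element $\mathcal C$ acts on $\rho_r$ by $-|r|^2-|\delta|^2$. So the range $|r|\geq R$ contributes at most $R^{-4}\|v_n(\mathcal Cf)\|^2\ll_fR^{-4}$. By Lemma~\ref{Twisted}, every compact set not containing $0$ contributes an exponentially small amount.

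For $r$ in a small ball $|r|\le r_0$, the operator $S_r$ has a simple top eigenvalue $\sigma(r)$, with a unit eigenvector $\eta_r$ that depends continuously on $r$. The rest of its spectrum has modulus at most $\sigma-c$. It follows that
\[
\|\lambda_G(m_K)v_n(f)\|^2=c_n\big(\|\rho_0(f)^*\eta\|^2+o(1)\big)+o(1),
\]
where
\[
c_n=\frac{n^{\ell/2}}{\sigma^{2n}}\int_{|r|\le r_0}\sigma(r)^{2n}|\langle1,\eta_r\rangle|^2\,d\sph(r)
\]
does not depend on $f$.

First take $f$ non-zero, non-negative and right $K$-invariant. Then \eqref{Spherical} and Lemma~\ref{Transfer} show that $c_n\to2^{-\ell/2}c_\mu\langle\eta,1\rangle^2$. Now apply Lemma~\ref{Transfer} to an arbitrary $f$ and polarize. This proves \eqref{Spherical} for all real-valued $f,f'\in C_c^\infty(G)$.

This is \eqref{LLTG}, along even $n$, for the test function $g\mapsto\int f(x)f'(gx)\,dm_G(x)$. The first assertion of Lemma~\ref{Transfer} gives the same limit along odd $n$. Such test functions approximate every real-valued function in $C_c(G)$ uniformly, with supports in a fixed compact set. Since the measures $n^{\ell/2}\sigma^{-n}\mu^{*n}$ are locally bounded, Theorem~\ref{Positive} follows.\qed

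\begin{proof}[Proof of Corollary~\ref{Phase}]
Let $G$ be simple. By \cite[Theorem 3.1]{BISG} and \cite[Theorem 1.7]{Kogler}, every countable dense subgroup with algebraic entries carries a symmetric, finitely supported probability measure for which $S_0$ is quasicompact. For self-adjoint operators, quasicompactness means that the essential norm is smaller than the norm, and this is an open condition. Mixing in a small multiple of a symmetric, finitely supported, non-degenerate measure with algebraic entries, we obtain a non-degenerate measure $\mu_1$ with the same properties. By openness again, Theorem~\ref{Positive} applies to $(1-t)\mu_0+t\mu_1$ for $t$ close to $1$. Theorem~\ref{Main} applies for small $t>0$.
\end{proof}

\end{document}
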